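\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\textbf{Rigidity for Critical Lane--Emden Systems of Every Real Order\\ on Complete Non-compact Manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the system
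\[
u=(-\Delta)^{-m}v^p,\qquad v=(-\Delta)^{-m}u^q,\qquad pq>1,
\]
of any real order $2m>0$ on a complete non-compact manifold $M^n$ with non-negative Ricci curvature. We show that a positive solution with $(p,q)$ on or below the critical hyperbola exists only if $(p,q)$ is critical and $M=\R^n$, and that it then has finite energy and is radial. Nothing is assumed at infinity. For integer $m$ the same holds for the differential system, with no sign condition on the intermediate Laplacians. The proof rests on a Pohozaev inequality built from the torsion functions of level sets, which is valid for arbitrary increasing nonlinearities.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $M^n$ is a complete, connected, non-compact Riemannian manifold with $n\ge2$ and $\Ric\ge0$. Let $P_t=e^{t\Delta}$ be its heat semigroup. For real $m>0$ define, on non-negative functions,
\[
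G=(-\Delta)^{-m}=\frac1{\Gamma(m)}\int_0^\infty t^{m-1}P_t\,dt .
\]
We study the system
\begin{equation}\label{sys}
u=Gv^p,\qquad v=Gu^q,\qquad u,v\in C(M,\R_+),
\end{equation}
where $\R_+=(0,\infty)$, and, when $m$ is an integer, its differential form
\begin{equation}\label{pde}
(-\Delta)^mu=v^p,\qquad(-\Delta)^mv=u^q,\qquad u,v\in C^{2m}(M,\R_+).
\end{equation}
The exponents satisfy
\begin{equation}\label{hyp}
p,q>0,\qquad pq>1,\qquad\frac1{p+1}+\frac1{q+1}\ge\frac{n-2m}n .
\end{equation}
We call $(p,q)$ \emph{critical} if the last inequality is an equality.

On $\R^n$, the critical system \eqref{sys} is the Euler--Lagrange system of the Hardy--Littlewood--Sobolev inequality. The choice $m=2$, $p=q$, $u=v$ in \eqref{pde} gives $\Delta^2u=u^{\frac{n+4}{n-4}}$. For this equation Li--Wu--Zhou \cite{LWZ} proved that a positive solution forces $M=\R^n$, provided that $u\in L^{\frac{2n}{n-4}}(M)$, or that $n=5$ and $\limsup_{x\to\infty}\Delta u\le0$. They also allow certain growth conditions in place of integrability. We remove all such hypotheses, and we treat every order and the whole critical hyperbola.

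\begin{theorem}\label{T1}
Let $m>0$ be real and assume \eqref{hyp}. Then \eqref{sys} has a solution if and only if $(p,q)$ is critical and $M$ is isometric to $\R^n$. In that case every solution satisfies $u\in L^{q+1}$ and $v\in L^{p+1}$, and $u,v$ are radially decreasing about a common point. If moreover $p=q$ and $u=v$, then
\begin{equation}\label{bubble}
u(x)=\Big(\frac{\Gamma(\frac n2+m)}{\Gamma(\frac n2-m)}\Big)^{\frac{n-2m}{4m}}\Big(\frac{2\lambda}{\lambda^2+|x-x_0|^2}\Big)^{\frac{n-2m}2},\qquad\lambda>0,\quad x_0\in\R^n .
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Let $m\ge1$ be an integer. Then Theorem \ref{T1} holds with \eqref{pde} in place of \eqref{sys}. In particular, for $n>2m$, if $(-\Delta)^mu=u^{\frac{n+2m}{n-2m}}$ has a positive solution, then $M=\R^n$ and $u$ is given by \eqref{bubble}.
\end{theorem}

For decaying solutions of finite energy the nonlinearities may be arbitrary increasing functions. The Euclidean Pohozaev identity then becomes an inequality which detects flat space.

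\begin{theorem}\label{T3}
Let $m>0$. Let $\phi,\psi$ be continuous and strictly increasing on $[0,\infty)$ with $\phi(0)=\psi(0)=0$, and let $\Phi,\Psi$ be their primitives vanishing at $0$. Suppose that $u=G\psi(v)$ and $v=G\phi(u)$ are positive, continuous and tend to $0$ at infinity, and that $\int_Mu\phi(u)<\infty$. Then
\[
n\int_M\Phi(u)+n\int_M\Psi(v)\le(n-2m)\int_Mu\phi(u),
\]
and the inequality is strict unless $M$ is isometric to $\R^n$.
\end{theorem}

For the second-order equation under $\Ric\ge0$, the subcritical Liouville theorem is due to Gidas--Spruck \cite{GS}. Rigidity at the critical exponent was obtained under extra assumptions by several authors, among them Catino--Monticelli \cite{CM}, and without them by He--Sun--Wang \cite{HSW}. In order four, the closest results are \cite{LWZ} and the subcritical theorem of Ma--Wu--Wu \cite{MWW}.

In $\R^n$, the scalar critical equation was classified by Lin \cite{Lin}, Wei--Xu \cite{WX}, Chen--Li--Ou \cite{CLO} and Y.~Y.~Li \cite{YYL}. For the critical system \eqref{sys}, Lieb \cite{Lieb} constructed finite energy solutions, and Hang \cite{Hang} proved that all of them are smooth and radial. The subcritical Euclidean Lane--Emden conjecture was settled in \cite{OAI}; see \cite{Le} for its polyharmonic version. Guo--Hu--Peng--Yuan \cite{GHPY} classified the solutions of the critical system with $m=1$ in $\R^n$. We do not address the uniqueness of the radial profile when $p\ne q$.

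Neither reflections nor dilations are available on $M$, and for $p\neq q$ there is in general no explicit solution on which to model an invariant tensor. We instead dilate each level set separately, along the gradient of its own torsion function. The resulting Pohozaev defect turns out to be a sum of non-negative terms of Li--Yau type (Proposition \ref{defect}).

Several ingredients have precedents. Torsion functions were used to deform level sets in planar symmetry problems by G\'omez-Serrano--Park--Shi--Yao \cite{GPSY}. Lemma \ref{key} is a variant of the estimates of Li--Yau \cite{LY} and Bakry--Ledoux \cite{BL}. A non-negative defect is combined with compactness to remove energy assumptions in \cite{GHPY} and, for the CR Yamabe equation, in \cite{JL}. We also use the doubling argument of \cite{PQS}, and Farina's observation \cite{Far} that stability outside a compact set gives finite energy at the critical exponent.

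We write $|A|$ for volume, $\langle\cdot,\cdot\rangle$ for the integral pairing, and $\omega_n$ for the volume of the Euclidean unit ball. Given a base point $o$, put $d=d(o,\cdot)$ and $B_r=B(o,r)$. By the Bishop--Gromov theorem, $\theta(x,r)=r^{-n}|B(x,r)|$ is non-increasing in $r$ and at most $\omega_n$. The positive constants $c,C$ depend on $n,m,p,q$ and on the parameters fixed in the argument at hand.

Section 2 contains the a priori estimates and reduces \eqref{pde} to \eqref{sys}. Section 3 proves the Pohozaev inequality. Section 4 studies solutions with small defect, and Section 5 proves the theorems.

\section{A Priori Estimates}

\subsection{Preliminaries}

The heat kernel $H_t$ has total mass one and satisfies (see \cite{LY,SC})
\begin{equation}\label{gauss}
\begin{gathered}
c\,e^{-Cd(x,y)^2/t}\le|B(x,\sqrt t)|\,H_t(x,y)\le Ce^{-cd(x,y)^2/t},\\
\sqrt t\,|\nabla H_t|+t|\Delta H_t|+t^{3/2}|\nabla\Delta H_t|\le CH_{Ct},
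\end{gathered}
\end{equation}
as well as
\begin{equation}\label{liyau}
\Delta\log H_t+\frac n{2t}\ge0,\qquad t^{\frac n2}H_t(x,y)\ge s^{\frac n2}H_s(x,x)e^{-\frac{d(x,y)^2}{4(t-s)}}\quad(s<t).
\end{equation}
The first inequality in \eqref{liyau} shows that $t^{n/2}H_t$ is non-decreasing in $t$. Integrating these bounds in $t$, we find that the kernel of $G$, when finite, satisfies
\begin{equation}\label{green}
\begin{gathered}
|\nabla_xG(x,y)|\le\frac{C\,G(x,y)}{d(x,y)},\qquad\fint_{B(x,r)}G(\cdot,y)\le C\,G(x,y),\\
G(x,y')\le C\,G(x,y)\quad\text{if }d(x,y)\le4d(x,y').
\end{gathered}
\end{equation}
We shall use the standard iteration lemma: for a bounded function $W\ge0$ on $[R,2R]$,
\begin{equation}\label{iter}
W(r)\le\tfrac12W(r')+\frac{L}{(r'-r)^a}+L'\ \text{ for all }r<r'\quad\Longrightarrow\quad W(R)\le C_a(LR^{-a}+L').
\end{equation}

Set
\[
f=u^q,\quad g=v^p,\quad\alpha=\frac{2m(p+1)}{pq-1},\quad\beta=\frac{2m(q+1)}{pq-1},\quad N=\alpha+\beta+2m .
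\]
Then $q\alpha=N-\alpha$ and $p\beta=N-\beta$. Condition \eqref{hyp} reads $N\ge n$, and $(p,q)$ is critical when $N=n$. We fix $0<\gamma<\min\{1,\alpha,\beta\}$ and introduce the length scale
\[
\ell=\min\{u^{-1/\alpha},v^{-1/\beta}\},\qquad\text{so that}\qquad\ell^{-N}=\max\{uf,vg\}.
\]
\emph{Rescaling by $\lambda$} means dividing distances by $\lambda$ and replacing $(u,v)$ by $(\lambda^\alpha u,\lambda^\beta v)$. It preserves \eqref{sys}. Every statement about $(u,f,\alpha,q)$ has a counterpart for $(v,g,\beta,p)$, which we use without comment.

\begin{lemma}\label{apriori}
Let $u,v$ be positive and continuous, with $u\ge Gg$ and $v\ge Gf$.
\begin{enumerate}
\item[(a)] $u\ge c\,t^mP_tg(x)$ on $B(x,\sqrt t)$, and $P_tg\le Ct^{(\beta-N)/2}$. In particular $\fint_{B(x,r)}g\le Cr^{\beta-N}$.
\item[(b)] $\int G(x,y)d(x,y)^\gamma g(y)\,dy\le Cu(x)^{1-\gamma/\alpha}$.
\item[(c)] If $0\le\varphi\le g$ and $\varphi\le L$ on $B(x,2r)$, then $P_t\varphi\le L+Cr^{\beta-N}$ on $B(x,r)$ for all $t$. On $B(x,r/2)$, the function $G\varphi$ has a bound and a modulus of continuity depending only on $L$ and $r$.
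\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{gauss}, $H_s(y,\cdot)\ge cH_t(x,\cdot)$ for $y\in B(x,\sqrt t)$ and $s\in[Ct,2Ct]$. This gives the lower bound for $u$, and shows that $P_tg(x)$ is finite. It follows that $P_tf\ge c(t^mP_tg)^q$ and $P_tg\ge c(t^mP_tf)^p$. Since $pq>1$, (a) follows.

For (b), use $d(x,y)^\gamma H_t\le Ct^{\gamma/2}H_{Ct}$ and split the time integral at $T$. The result is at most $CT^{\gamma/2}u(x)+CT^{(\gamma-\alpha)/2}$. Take $T=u(x)^{-2/\alpha}$.

For (c), note that $H_t(y,z)\le CH_{Cr^2}(y,z)$ when $t\le r^2\le d(y,z)^2$. With (a), this bounds $P_t\varphi$. Small and large times therefore contribute uniformly little to $G\varphi$, and the remaining times are controlled by the gradient bound in \eqref{gauss}.
\end{proof}

\subsection{Integral Representation}

Bounds on higher Laplacians of cut-off functions are not available under $\Ric\ge0$. The next proof needs only the first Laplacian.

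\begin{proposition}\label{repr}
If $m$ is an integer and $pq>1$, every solution of \eqref{pde} solves \eqref{sys}.
\end{proposition}

\begin{proof}
The solution is smooth by elliptic regularity. Fix $R$ and define the finite quantities
\[
[w]_{a,\nu}=\sup_{d(x)+4r\le R}r^a\Big(\fint_{B(x,r)}|w|^\nu\Big)^{1/\nu},\qquad\cM_j=[\Delta^ju]_{\alpha+2j,1}.
\]
By volume doubling, these also control the averages over $B(x,2r)$. Consider an admissible ball and rescale so that $r=1$. By \cite{CC} there is a cut-off function $\eta$, equal to $1$ on $B(x,1)$ and supported in $B(x,2)$, with $|\nabla\eta|+|\Delta\eta|\le C$. Testing the equation with $\eta$ gives $\cM_m\le C\cM_{m-1}$.

For smooth $w$ we have
\begin{equation}\label{duh}
\eta w=P_t(\eta w)-\int_0^tP_s\big[\eta\Delta w+2\operatorname{div}(w\nabla\eta)-w\Delta\eta\big]\,ds .
\end{equation}
By \eqref{gauss}, the operators $P_s\operatorname{div}$ and $P_s\Delta$ have $L^1$ norms at most $Cs^{-1/2}$ and $Cs^{-1}$. Take $w=\Delta^ju$ with $1\le j<m$, and move one Laplacian onto $P_t$ in the first term. For $t\le1$ we obtain
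\[
\cM_j\le Ct^{-1}\cM_{j-1}+C\sqrt t\,\cM_j+Ct\,\cM_{j+1}.
\]
Choosing $t$ small and descending from $j=m-1$, we get $\cM_j\le C\cM_{j-1}$. Hence $\cM_j\le C\cM_0$ for all $j\le m$.

Now fix $1<\nu<\frac n{n-1}$. For $s\le1$ and data supported in $B(x,2)$, the norms of $P_s$ and $\sqrt s\,P_s\operatorname{div}$ from $L^1$ to $L^\nu$ are at most $C(s^{n/2}|B(x,1)|)^{1/\nu-1}$. So \eqref{duh} with $w=u$ and $t=1$ gives $[u]_{\alpha,\nu}\le C\cM_0$. H\"older's inequality then yields $\cM_0\le C[u]_{\alpha,q}$, also when $q<1$. Therefore
\[
[u]_{\alpha,1}^q\le C[\Delta^mv]_{\beta+2m,1}\le C[v]_{\beta,1},\qquad\text{and likewise}\qquad[v]_{\beta,1}^p\le C[u]_{\alpha,1}.
\]
Since $pq>1$, all $\cM_j$ are bounded independently of $R$. Thus $\fint_{B(x,r)}|\Delta^ju|\le Cr^{-\alpha-2j}$ on every ball.

With \eqref{gauss}, this gives $|P_t\Delta^ju|\le Ct^{-\alpha/2-j}$. It also justifies $\partial_tP_t\Delta^ju=P_t\Delta^{j+1}u$, by the same cut-off functions. Taylor's formula reads
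\[
u=\sum_{j<m}\frac{T^j}{j!}P_T(-\Delta)^ju+\int_0^T\frac{t^{m-1}}{(m-1)!}P_tg\,dt .
\]
Letting $T\to\infty$ gives $u=Gg$.
\end{proof}

\section{Torsion Function Method}

\subsection{Key Lemma}

\begin{lemma}\label{key}
Let $\sa,\sfc\in L^1$ and $\sfb\in W^{1,1}$ have compact support, with $\sa,\sfc\ge0$, $\sfc\not\equiv0$ and $|\nabla\sfb|^2\le\sa\sfc$. For $t>0$ put
\begin{gather*}
\sfc_t=P_t\sfc,\qquad\sfb_t=P_t(\sfb+2t\sfc),\qquad\sa_t=P_t(\sa+2nt\sfc)+4t\Delta P_t(\sfb+t\sfc),\\
X_t=-\nabla\sfb_t/\sfc_t,\qquad E_t=\sa_t-\sfc_t|X_t|^2 .
\end{gather*}
Then $E_t\ge0$, and
\begin{equation}\label{boch}
(\partial_t-\Delta)E_t=2\sfc_t\big(|\nabla X_t-\mathrm{Id}|^2+\Ric(X_t,X_t)\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $L=\partial_t-\Delta$ and omit the subscript $t$. We have $L\sfc=0$, $L\sfb=2\sfc$ and $L\sa=4\Delta\sfb+2n\sfc$. Bochner's formula gives
\[
L\frac{|\nabla\sfb|^2}{\sfc}=-4X\cdot\nabla\sfc-2\sfc|\nabla X|^2-2\sfc\,\Ric(X,X).
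\]
Since $\Delta\sfb=-\sfc\operatorname{div}X-X\cdot\nabla\sfc$, \eqref{boch} follows.

To prove $E_t\ge0$, replace the initial data by $(P_\varepsilon\sa,P_\varepsilon\sfb,P_\varepsilon\sfc+\varepsilon)$. The hypothesis persists, because $|\nabla P_\varepsilon\sfb|^2\le(P_\varepsilon|\nabla\sfb|)^2\le P_\varepsilon\sa\,P_\varepsilon\sfc$. Now $E$ is bounded on finite time intervals, $E_0\ge0$ and $LE\ge0$. The maximum principle gives $E\ge0$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Construction of the Defect}

For a bounded open set $A$, let $\tau_A\in H_0^1(A)$ solve $-\Delta\tau_A=1$ in $A$, and extend it by zero. It is bounded and non-negative. The distribution
\[
\sigma_A=\Delta\tau_A+1_A
\]
is a non-negative measure on $\partial A$ of mass $|A|$. To see its sign, test the equation with $\varphi\min\{1,\tau_A/\varepsilon\}$, where $\varphi\ge0$. For a Euclidean ball centred at the origin, $-n\nabla\tau_A=x$, and $n\sigma_A$ is the variation of $1_A$ under dilation.

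For bounded open sets $A,A'$ and $t>0$, define
\begin{align*}
\cR_A(\cdot,t)&=nP_t1_A+\Delta P_t(n\tau_A+2t1_A),\\
D_t(A,A')&=\langle\cR_A,1_{A'}\rangle+n\langle\Delta P_t1_A,\tau_{A'}\rangle\\
&=(2t\partial_t-n)\langle1_A,P_t1_{A'}\rangle+n\langle\sigma_A,P_t1_{A'}\rangle+n\langle\sigma_{A'},P_t1_A\rangle .
\end{align*}

\begin{proposition}\label{defect}
Let $A\neq\emptyset$, $z=n\tau_A/2t$ and $\sfc=P_t(e^{-z}1_A)$, so that $0<\sfc\le1$. Let $X=-2t\nabla P_t1_A/\sfc$ and $E=2t\cR_A-\sfc|X|^2$. Then $E\ge0$ and
\begin{equation}\label{lower}
2tD_t(A,A')\ge\int_{A'}e^{-n\tau_{A'}/2t}\big(E+\sfc|X+n\nabla\tau_{A'}|^2\big)\ge0 .
\end{equation}
Moreover, with $H=H_t(y,\cdot)$,
\begin{equation}\label{Rform}
\cR_A(y,t)=2t\int_AHe^{-z}\Big(\Delta\log H+\frac n{2t}+|\nabla\log H-\nabla z|^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $t$. For $k\ge0$ introduce the Poisson weights and their first two primitives in $z$:
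\[
\pi_k=1_A\,e^{-z}\frac{z^k}{k!},\qquad\Pi_k=\sum_{i>k}\pi_i,\qquad\Xi_k=\sum_i(i-k-1)_+\pi_i .
\]
Then $\nabla\Pi_k=\pi_k\nabla z$ and $\nabla\Xi_k=\Pi_k\nabla z$. Since $\Pi_k\in H_0^1(A)$, we may test the equation for $z$ with $\Pi_k\varphi$. This gives $\Delta\Xi_k=\pi_k|\nabla z|^2-\frac n{2t}\Pi_k$ on all of $M$. Apply Lemma \ref{key} to
\[
\sfc^k=\pi_k,\qquad\sfb^k=2t\Pi_k,\qquad\sa^k=4t^2\pi_k|\nabla z|^2=4t^2\Delta\Xi_k+2nt\Pi_k .
\]
At the fixed time $t$,
\[
\sfb^k_t=2tP_t(\Pi_k+\pi_k),\qquad\sa^k_t=4t^2\Delta P_t(\Xi_k+2\Pi_k+\pi_k)+2ntP_t(\Pi_k+\pi_k).
\]
For $k=0$ we have $\Pi_0+\pi_0=1_A$ and $\Xi_0+\Pi_0=z$. Hence $\sa_t^0=2t\cR_A$, $X^0_t=X$ and $E^0_t=E\ge0$. Computing $\sa^0_t(y)$ from $\sa^0=4t^2\pi_0|\nabla z|^2$, with one integration by parts in the term containing $\sfb^0$, gives \eqref{Rform}.

Let primes denote the same objects for $A'$, and set
\[
J_k=\int_M\big(\sa_t^k\,\sfc'^k+\sfc_t^k\,\sa'^k-2\nabla\sfb_t^k\cdot\nabla\sfb'^k\big)=\int_M\pi_k'\big(E_t^k+\sfc_t^k|X_t^k+n\nabla\tau_{A'}|^2\big)\ge0 .
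\]
The term $J_0$ is the integral in \eqref{lower}. It therefore suffices to prove that $\sum_kJ_k=2tD_t(A,A')$.

Write $[\varphi,\varphi']=\langle P_t\varphi,\varphi'\rangle$ and $\{\varphi,\varphi'\}=\langle\Delta P_t\varphi,\varphi'\rangle$. Integration by parts gives
\begin{align*}
J_k={}&4t^2\big(\{\Xi_k+2\Pi_k+\pi_k,\pi_k'\}+\{\pi_k,\Xi_k'\}+2\{\Pi_k+\pi_k,\Pi_k'\}\big)\\
&+2nt\big([\Pi_k+\pi_k,\pi_k']+[\pi_k,\Pi_k']\big).
\end{align*}
Expand in $\pi_i,\pi_l'$ and sum over $k$. All series converge absolutely and uniformly, because $z$ and $z'$ are bounded. The coefficient of $2nt[\pi_i,\pi_l']$ is $1$. The coefficient of $4t^2\{\pi_i,\pi_l'\}$ is
\[
(i-l+1)_++(l-i-1)_++2\min\{i+1,l\}=i+l+1 .
\]
Since $\sum\pi_i=1_A$ and $\sum i\pi_i=z$,
\[
\sum_kJ_k=2nt[1_A,1_{A'}]+4t^2\big(\{z,1_{A'}\}+\{1_A,z'\}+\{1_A,1_{A'}\}\big)=2tD_t(A,A').\qedhere
\]
\end{proof}

In the rest of this subsection, $f,g\ge0$ are arbitrary bounded lower semicontinuous functions with compact support, and the kernel of $G$ is assumed finite. Put $A_s=\{f>s\}$, $A'_{s}=\{g>s\}$ and $\sigma_f=\int_0^\infty\sigma_{A_s}\,ds$. Define
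\[
\cD(f,g)=\frac1{\Gamma(m)}\iiint_{\R_+^3}t^{m-1}D_t(A_s,A'_{s'})\,ds\,ds'\,dt\ge0 .
\]
The function $Z(t)=\langle f,P_tg\rangle$ satisfies $t^mZ(t)\le C\int_t^{2t}s^{m-1}Z(s)\,ds\to0$ as $t\to\infty$. Integrating by parts in $t$, we get
\begin{equation}\label{poh}
\cD(f,g)=n\langle\sigma_f,Gg\rangle+n\langle\sigma_g,Gf\rangle-(n+2m)\langle f,Gg\rangle .
\end{equation}
If $f$ is continuous, then $f=s$ on $\partial A_s$. So for any Borel function $\varphi\ge0$,
\begin{equation}\label{layer}
\langle\sigma_f,\varphi(f)\rangle=\int_0^\infty\varphi(s)|A_s|\,ds .
\end{equation}

\begin{lemma}\label{rigid}
Let $f_j,g_j$ be increasing sequences of non-zero, non-negative, continuous functions with compact support. Suppose that for each $s>0$ the torsion functions of $\{f_j>s\}$ and $\{g_j>s\}$ are bounded uniformly in $j$. If $\cD(f_j,g_j)\to0$, then $M$ is isometric to $\R^n$.
\end{lemma}

\begin{proof}
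By Fatou's lemma, there are $s,s',t$ such that $A_j=\{f_j>s\}$ and $A_j'=\{g_j>s'\}$ are non-empty and $D_t(A_j,A_j')\to0$ along a subsequence. The functions $\pi_0,\Pi_0,\Xi_0$ attached to $A_j$ converge pointwise and boundedly. The evolutions of $(\sa^0,\sfb^0,\sfc^0)$ therefore converge smoothly on $M\times\R_+$.

The limit satisfies $\sfc>0$, $E\ge0$ and \eqref{boch}. By \eqref{lower}, $E$ vanishes at some point at time $t$. The strong maximum principle gives $E\equiv0$ at earlier times, and hence $\nabla X=\mathrm{Id}$. So $|X|^2/2$ has gradient $X$ and Hessian $\mathrm{Id}$. By Tashiro's theorem \cite{Tas}, a complete manifold carrying such a function is Euclidean.
\end{proof}

\subsection{A Localized Inequality}

We return to $f=u^q$ and $g=v^p$, under the assumptions of Lemma \ref{apriori}. If $A\subset\{f>s\}$, then $P_t1_A\le Cs^{-1}t^{-q\alpha/2}$, which equals $\frac12$ for a suitable $t=Cs^{-2/(q\alpha)}$. Since $\Delta\tau_A\ge-1$, we have $\tau_A\le P_t\tau_A+t\le\frac12\sup\tau_A+t$. Therefore
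\begin{equation}\label{tors}
\tau_A\le Cs^{-2/(q\alpha)}\qquad\text{for every bounded open set }A\subset\{f>s\}.
\end{equation}
This bound does not depend on the diameter of $A$, and it is what makes the cut-off errors small.

Let $0\le\eta\le1$ be $\varrho^{-1}$-Lipschitz and vanish outside $B_r$. The main example is $\eta_R=\min\{1,(2-d/R)_+\}$, for which $\varrho=R$ and $r=2R$. With $\kappa=1+\frac1{2m}$, put
\begin{gather*}
\tilde u=\eta^{\kappa\alpha}u,\qquad\tilde v=\eta^{\kappa\beta}v,\qquad\tilde f=\tilde u^q,\qquad\tilde g=\tilde v^p,\\
\delta\tilde f=n\sigma_{\tilde f}-\frac{nq}{q+1}\tilde f,\qquad\delta\tilde g=n\sigma_{\tilde g}-\frac{np}{p+1}\tilde g,\qquad\cE=\sum_{a\in\{\gamma,\alpha,\beta\}}\varrho^{-a}\int_{B_r}\ell^{a-N}.
\end{gather*}

\begin{proposition}\label{local}
Let $u=Gg+h_1$ and $v=Gf+h_2$, where $h_1,h_2\ge0$ are continuous and supported in $\{\eta=1\}$. Assume that $N=n$, or that $N>n$ and $h_1=h_2=0$. Then
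\[
\cD(\tilde f,\tilde g)+m\Big(1-\frac nN\Big)\int_{\{\eta=1\}}\ell^{-N}+\langle\delta\tilde f,h_1\rangle+\langle\delta\tilde g,h_2\rangle\le C\cE .
\]
\end{proposition}

\begin{proof}
We rewrite \eqref{poh} as
\begin{equation}\label{poh2}
\cD(\tilde f,\tilde g)+2m\Big(1-\frac nN\Big)\langle\tilde f,G\tilde g\rangle=\langle\delta\tilde f,G\tilde g\rangle+\langle\delta\tilde g,G\tilde f\rangle .
\end{equation}
Let $b=\kappa p\beta=\kappa\alpha+2m+1$ and $\zeta=\eta^{2m+1}$. Then $G\tilde g=\zeta\tilde u-h_1+\mathcal C$, where
\[
\mathcal C(x)=\int G(x,y)\big(\eta(y)^b-\eta(x)^b\big)g(y)\,dy .
\]
We have
\[
|\eta(y)^b-\eta(x)^b|\le C\eta(x)^{b-1}\Big(\frac{d(x,y)}\varrho\Big)^\gamma+C\min\Big\{1,\frac{d(x,y)}\varrho\Big\}^b .
\]
Lemma \ref{apriori}(a),(b) and $b>\alpha$ give $|\mathcal C|\le C\varrho^{-\gamma}\tilde u^{1-\gamma/\alpha}+C\varrho^{-\alpha}$. By \eqref{layer}, $\langle\sigma_{\tilde f}+\tilde f,|\mathcal C|\rangle\le C\cE$.

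Next let $A_s=\{\tilde f>s\}$. Since $\tilde u=s^{1/q}$ on $\partial A_s$, the terms without torsion functions cancel:
\[
\langle\delta\tilde f,\zeta\tilde u\rangle=n\int_0^\infty s^{1/q}\langle\Delta\tau_{A_s},\zeta\rangle\,ds .
\]
The pairing on the right is at most $|A_s|$ in absolute value. Since $\int|\nabla\tau_A|^2=\int\tau_A$, it is also at most $C\varrho^{-1}|A_s|(\sup\tau_{A_s})^{1/2}$. By \eqref{tors} it is therefore at most $C\varrho^{-\gamma}s^{-\gamma/(q\alpha)}|A_s|$, and so $|\langle\delta\tilde f,\zeta\tilde u\rangle|\le C\cE$.

The term with $\delta\tilde g$ is treated in the same way. Finally, if $h_1=h_2=0$, the bound on $\mathcal C$ and its counterpart give
\[
2\langle\tilde f,G\tilde g\rangle\ge\int\zeta(\tilde u\tilde f+\tilde v\tilde g)-C\cE .
\]
Inserting these estimates into \eqref{poh2} completes the proof.
\end{proof}

\section{Blow-up Analysis}

In this section $N=n$. Thus $\alpha+\beta=n-2m$, $\frac{nq}{q+1}=n-\alpha$, and $\cD$ is invariant under rescaling. Multiplying the volume measure by a constant does not change the operators $P_t$ and $G$.

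\subsection{Radial Limits}

\begin{lemma}\label{limit}
Let $(u_j,v_j)$ solve \eqref{sys} on $(M_j,o_j)$, with the measures normalized by $|B_1|=\omega_n$. Suppose that on each annulus $\{1/R\le d\le R\}$ these functions lie, for large $j$, between positive constants independent of $j$. Let $A_{j,s}\subset\{f_j>s\}$ be bounded open sets that agree with $\{f_j>s\}$ in $B_{R_j}$, where $R_j\to\infty$. Assume that
\[
\cR_{A_{j,s}}(o_j,t)\to0\qquad\text{in }L^1_{\rm loc}(\R_+^2,ds\,dt).
\]
Then the following hold along a subsequence.
\begin{enumerate}
\item[(a)] $|B_r|\to\omega_nr^n$ for every $r$.
\item[(b)] Let $0\le\varphi_j\le f_j$ or $0\le\varphi_j\le g_j$, and let $\varphi_j-\varphi\circ d\to0$ in $L^1(B_R)$ for every $R$, where $\varphi\in L^1_{\rm loc}(\R^n)$ is radial. Then $G\varphi_j-(G\varphi)\circ d\to0$ uniformly on each closed annulus or ball about $o_j$ near which the $\varphi_j$ are uniformly bounded.
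\item[(c)] There are strictly decreasing radial functions $U=GV^p$ and $V=GU^q$ on $\R^n\setminus\{0\}$ such that $u_j-U\circ d\to0$ and $v_j-V\circ d\to0$ uniformly on annuli.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the index $j$ where possible and write $H_t=H_t(o,\cdot)$.

\emph{Step 1: the heat kernel.} By Lemma \ref{apriori}(a), $A_{j,s}\supset B_R$ when $s$ is small and $j$ is large. So \eqref{Rform} and \eqref{tors} show that $H_t(\Delta\log H_t+\frac n{2t})\to0$ in $L^1$ on $B_R\times[1/R,R]$. We have
\[
\frac d{dt}\big(t^{\frac n2}H_{2t}(o)\big)=\frac d{dt}\Big(t^{\frac n2}\int H_t^2\Big)=t^{\frac n2}\int H_t^2\Big(\Delta\log H_t+\frac n{2t}\Big),
\]
and the integrand has uniform Gaussian tails. Hence, along a subsequence, $t^{n/2}H_t(o)$ converges to a constant $\Theta>0$ independent of $t$.

Put $H_t^0=\Theta t^{-n/2}e^{-d^2/4t}$. By \eqref{liyau}, $H_t\ge H_t^0-o(1)$ uniformly. Since $\Delta d^2\le2n$, the function $H^0$ is a subsolution of the heat equation. Thus
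\[
\int H_tH_t^0\ge H_{2t}^0(o)=\int H_t^2+o(1).
\]
It follows that $\int H_t|H_t-H_t^0|\to0$. By \eqref{gauss}, $H_t-H_t^0\to0$ uniformly and in $L^1$. In particular $\int H_t^0\to1$ for every $t$, and uniqueness of the Laplace transform gives (a).

By the semigroup law, $P_t(\varphi\circ d)-(P_t\varphi)\circ d\to0$ uniformly when $\varphi$ is a Gaussian. By the Stone--Weierstrass theorem, the same holds for all continuous radial $\varphi$ vanishing at infinity. For $\varphi_j$ as in (b), approximation in $L^1$ and Lemma \ref{apriori}(a) then give $P_t\varphi_j-(P_t\varphi)\circ d\to0$ uniformly on balls. Integrating in $t$, with the bounds of Lemma \ref{apriori}(a),(c), proves (b).

\emph{Step 2: the level sets.} The measures $\Delta(H_t-H_t^0)$ have locally bounded total variation, because $\Delta d^2\le2n$. Integration by parts therefore gives $\nabla(H_t-H_t^0)\to0$ in $L^2(B_R)$ for every $R$. Pass to a subsequence along which $\cR_{A_{j,s}}(o,t)\to0$ for almost every $(s,t)$. By \eqref{Rform}, for almost every $s$ the sets $A=A_{j,s}$ satisfy
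\[
\xi:=1_A\nabla(2n\tau_A+d^2)\to0\qquad\text{in }L^2(B_R)\text{ for every }R.
\]
Fix $\varepsilon>0$. Let $\rho^2=\fint_{B_\varepsilon}2n\tau_A$ and $w=|2n\tau_A-(\rho^2-d^2)_+|$. The Poincar\'e inequality gives $\fint_{B_\varepsilon}w\le C\varepsilon^2+o(1)$. Considering separately the sets $A\cap B_\rho$, $A\setminus B_\rho$ and $B_\rho\setminus A$, we find
\[
\nabla w\cdot\nabla d\le-2d\,1_{A\triangle B_\rho}+|\xi| .
\]
Test $\operatorname{div}(d^{1-n}\nabla d)\le0$ with $\zeta(d)w$, where $\zeta$ rises linearly from $0$ to $1$ on $[\varepsilon/2,\varepsilon]$ and falls back to $0$ on $[R,R+1]$. We obtain
\[
2\int_{A\triangle B_\rho}\zeta\,d^{2-n}\le C\varepsilon^{-n}\int_{B_\varepsilon}w+o(1)\le C\varepsilon^2+o(1).
\]
As $\varepsilon$ is arbitrary, there are radii $\rho_j$ with $|(A_{j,s}\triangle B_{\rho_j})\cap B_R|\to0$ for every $R$.

\emph{Step 3: the limit.} The $f_j$ are equicontinuous on annuli by Lemma \ref{apriori}(c). Suppose that $x_j,y_j$ lie in a fixed annulus, with $d(x_j)\le d(y_j)$ and $\lim f_j(x_j)<\lim f_j(y_j)$. Choose a level $s$ as in Step 2 between the two limits. For some fixed $\varepsilon>0$, the set $A_{j,s}$ contains $B(y_j,\varepsilon)$ and misses $B(x_j,\varepsilon)$. The first fact forces $\rho_j\ge d(y_j)-\varepsilon/8$ for large $j$. The second, applied to a smaller ball centred on a geodesic from $x_j$ to $o$, forces $\rho_j\le d(x_j)-\varepsilon/4$. This is a contradiction.

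Hence, along a subsequence, $f_j-U^q\circ d\to0$ uniformly on annuli, for some non-increasing $U$. The convergence also holds in $L^1(B_R)$, since $\int_{B_\varepsilon}f_j\le C\varepsilon^\alpha+o(1)$. Applying (b) first to $f_j$ and then to $g_j$ gives (c). The monotonicity is strict because the potential of a ball is strictly decreasing.
\end{proof}

\subsection{Exclusion of Slow Decay}

\begin{lemma}\label{slow}
Let $(u,v)$ solve \eqref{sys} with $\ell\ge cd$ on $M$, and put $Q(r)=r^{-\alpha}\int_{B_r}f+r^{-\beta}\int_{B_r}g$. Then $\liminf_{r\to\infty}Q(r)=0$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{apriori}(a), for large $r$ we have $\theta(o,r)\ge c$, and $u\ge cr^{-\alpha}$, $v\ge cr^{-\beta}$ on $B_r$.

\emph{Step 1: a radial limit.} The level sets $A_s=\{f>s\}$ and $A'_{s}=\{g>s\}$ are bounded. For the cut-off functions $\eta_R$, the error $\cE$ stays bounded. By Proposition \ref{local} and Fatou's lemma, $\iiint t^{m-1}D_t(A_s,A'_{s'})<\infty$.

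Choose $x_j\to\infty$ along which $d^\alpha u$ tends to its lower limit at infinity, and rescale by $d(x_j)$. After rescaling, $D_t(A_s,A'_{s'})\to0$ in $L^1_{\rm loc}(\R_+^3)$. If $\rho^{\beta-n}\le s'\le2\rho^{\beta-n}$, then $B_{c\rho}\subset A'_{s'}\subset B_{C\rho}$ for large $j$, and $\tau_{A'_{s'}}\le C\rho^2$. For $(s,t)$ in a compact set, $\nabla\cR_{A_s}$ and $\Delta P_t1_{A_s}$ are bounded, by \eqref{gauss} and \eqref{tors}. The definition of $D_t$ then gives
\[
\cR_{A_s}(o,t)\le C\rho^{-n}D_t(A_s,A'_{s'})+C\rho\qquad(\rho\le1).
\]
Letting $j\to\infty$ and then $\rho\to0$, we see that Lemma \ref{limit} applies. In the limit, $r^\alpha U$ and $r^\beta V$ lie between positive constants, and $r^\alpha U$ attains its minimum at $r=1$.

\emph{Step 2: passing to the line.} Put $\su(x)=r^\alpha U(r)$ with $r=e^x$, and $\sv(y)=r^\beta V(r)$ with $r=r_*e^y$. The system becomes
\[
\su(x)=\int_\R K(x-y)\sv(y)^p\,dy,\qquad\sv(y)=\int_\R K(x-y)\su(x)^q\,dx .
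\]
For $0<a<n-2m$ and $a'=n-2m-a$, one has the classical formula
\[
G|x|^{-a-2m}=4^{-m}\frac{\Gamma(a/2)\,\Gamma(a'/2)}{\Gamma(a/2+m)\,\Gamma(a'/2+m)}|x|^{-a}.
\]
It determines the Laplace transform of $K$. Up to a translation and a constant factor, $K$ is thus the convolution of $k_\beta(x)$ with $k_\alpha(-x)$, where $k_a(x)=e^{-ax}(1-e^{-2x})^{m-1}1_{x>0}$.

If $m\ge1$, the $k_a$ are log-concave, and so is $K$. If $m<1$, the $k_a$ decrease on $\R_+$, so the convolution is monotone on each half-line. In both cases we can choose $r_*$ so that $K$ increases on $(-\infty,0)$ and decreases on $(0,\infty)$.

\emph{Step 3: the sign of the defect.} Let $\Omega_j=\{u_j>U(1)\}$ and $\Omega_j'=\{v_j>V(r_*)\}$. Apply \eqref{poh2} to $\hat f=f_j1_{\Omega_j}$ and $\hat g=g_j1_{\Omega'_j}$; that identity is just \eqref{poh} rewritten. We have $G\hat g=u_j-h_j$, with $h_j=G(g_j-\hat g)$. Integrating over the levels of $\hat f$ gives
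\[
\langle\delta\hat f,u_j\rangle=\alpha U(1)^{q+1}|\Omega_j|\to n\omega_n\frac{\su(0)^{q+1}}{q+1}.
\]
By Lemma \ref{limit}(b), $h_j$ converges uniformly on balls to $h=G(V^p1_{|x|>r_*})$. The level sets of $\hat f$ converge to balls, and their boundaries to spheres. For a Euclidean ball,
\[
n|B_r|h(r)-(n-\alpha)\int_{B_r}h=\int_{B_r}(\alpha h+x\cdot\nabla h).
\]
The level sets satisfy $|\{\hat f>s\}|\le Cs^{-n/(n-\alpha)}$, so dominated convergence gives
\[
\langle\delta\hat f,h_j\rangle\to\int_{B_1}U^q(\alpha h+x\cdot\nabla h)=n\omega_n\iint_{x<0<y}K'(x-y)\su(x)^q\sv(y)^p .
\]
Adding the symmetric terms and using $\cD(\hat f,\hat g)\ge0$, we arrive at
\begin{equation}\label{force}
I:=\iint_{xy<0}|K'(x-y)|\,\su(x)^q\sv(y)^p\,dx\,dy\le\frac{\su(0)^{q+1}}{q+1}+\frac{\sv(0)^{p+1}}{p+1}.
\end{equation}

\emph{Step 4: a lower bound for $I$.} Recall that $\su\ge\su(0)$. Write $\sv=b+\sv_++\sv_-$, where
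\[
b=\su(0)^q\int K,\qquad\sv_\pm(y)=\int_{\pm x>0}K(x-y)\big(\su(x)^q-\su(0)^q\big)\,dx\ge0 .
\]
Then $\sv_-$ decreases to $0$ on $(0,\infty)$, $\sv_+$ increases from $0$ on $(-\infty,0)$, and
\[
I=\su(0)^{q+1}+\int_0^\infty\sv^p(-\sv_-')+\int_{-\infty}^0\sv^p\,\sv_+' .
\]
For $0<\lambda<\sv(0)$, let $(y_-,y_+)$ be the component of $\{\sv>\lambda\}$ containing $0$. We claim that
\begin{equation}\label{claim}
\sv_-(y_+)+\sv_+(y_-)\le(\lambda-b)_+ .
\end{equation}
This is clear if an endpoint is infinite. Otherwise, the function $K(x-y_+)-K(x-y_-)$ is non-positive for $x<y_-$, non-decreasing on $(y_-,y_+)$, and non-negative for $x>y_+$. So it is either non-negative on $x>0$ or non-positive on $x<0$. Accordingly $\sv_+(y_-)\le\sv_+(y_+)$ or $\sv_-(y_+)\le\sv_-(y_-)$. Since $\sv(y_\pm)=\lambda$, either inequality gives \eqref{claim}.

By the layer-cake formula and \eqref{claim},
\[
I-\su(0)^{q+1}\ge\int_0^{\sv(0)}\big(\sv(0)-\max\{\lambda,b\}\big)\,d(\lambda^p)=\frac{\sv(0)^{p+1}-b^{p+1}}{p+1}.
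\]
Also $\su(0)\ge b^p\int K$, so $b^{p+1}\le\su(0)^{q+1}$. With \eqref{force} this gives $1\le\frac1{p+1}+\frac1{q+1}$, contradicting $pq>1$.
\end{proof}

\subsection{Rigidity from a Neck}

We say that $(u,v)$ has a \emph{$\Lambda$-neck} if, for some base point and after a rescaling and possibly an exchange of $u$ and $v$,
\begin{equation}\label{neck}
g<\frac{\mu}{\Lambda|B_\Lambda|}\quad\text{and}\quad u<4G(g1_{B_1})\quad\text{on }\overline{B}_\Lambda\setminus B_1,\qquad\text{where }\mu=\int_{B_1}g .
\end{equation}

\begin{lemma}\label{radneck}
A radially decreasing solution $(U,V)$ of \eqref{sys} on $\R^n$ has a $\Lambda$-neck about the origin for every $\Lambda>1$.
\end{lemma}

\begin{proof}
Monotonicity and Lemma \ref{apriori}(a) give $\ell\ge c|x|$. By Lemma \ref{slow} and monotonicity again, $\liminf_{r\to\infty}r/\ell(r)=0$. Let $r_i$ minimize $r/\ell(r)$ on $[1,i]$. Then $r_i\to\infty$, $\varepsilon_i=r_i/\ell(r_i)\to0$, and $\ell(r_i/2)\le\ell(r_i)/2$ for large $i$.

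Put $U_i=\ell(r_i)^\alpha U(r_i\,\cdot)$ and $V_i=\ell(r_i)^\beta V(r_i\,\cdot)$. Then $U_i=G\nu_i$ with $\nu_i=\varepsilon_i^{2m}V_i^p$. Since $U_i(1)\le1$, the masses $\int_{B_2}\nu_i$ are bounded. The potential of $\nu_i1_{B_2}$ is radially decreasing, so it is bounded by its averages over balls. It follows that $U_i\le C(1+|x|^{2m-n})$, and the same holds for $V_i$. Hence $\nu_i\to0$ uniformly away from the origin. Along a subsequence,
\[
U_i\to\mu\,G(0,\cdot)+k,\qquad V_i\to\mu'G(0,\cdot)+k'
\]
locally uniformly in $\R^n\setminus\{0\}$, where $\mu,\mu',k,k'\ge0$ are constants and $\mu=\lim\int_{B_1}\nu_i$.

Because $\ell(r_i/2)\le\ell(r_i)/2$, the two limits are not both constant. Say $\mu>0$, and choose $\rho$ so small that $k\le\mu G(0,\cdot)$ on $B_{\Lambda\rho}$. On $\{\rho\le|x|\le\Lambda\rho\}$ we then have $\nu_i\to0$ and $U_i\le3G(\nu_i1_{B_\rho})$ for large $i$, while $\int_{B_\rho}\nu_i\to\mu$. This is \eqref{neck} at the scale $\rho r_i$.
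\end{proof}

\begin{proposition}\label{neckrigid}
There is $\Lambda=\Lambda(n,m,p,q)$ such that, if a solution of \eqref{sys} has a $\Lambda$-neck, then $\int_M\ell^{-n}<\infty$ and $M$ is isometric to $\R^n$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be large and $\mu'=\int_{B_{\Lambda/4}}f$. By the pigeonhole principle there is $R\in[\Lambda^{1/4},\Lambda^{1/2}]$ with
\begin{equation}\label{pigeon}
\int_{B_{2R}\setminus B_{R/2}}f\le\frac{C\mu'}{\log\Lambda}.
\end{equation}
Take continuous functions $0\le\chi_1,\chi_2\le1$. Let $\chi_1$ equal $1$ on $B_R$ and be supported in $B_{2R}$. Let $\chi_2$ equal $1$ on $B_{\Lambda/2}$ and be supported in $B_\Lambda$. Monotone iteration from zero produces a solution of
\[
u_*=\chi_1u+(1-\chi_1)Gv_*^p,\qquad v_*=\chi_2v+(1-\chi_2)Gu_*^q
\]
which lies below every non-negative supersolution, in particular below $(u,v)$. It is positive, and continuous by Lemma \ref{apriori}(c). Define $f_*,g_*,\ell_*$ from it as before. Then
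\[
u_*=Gg_*+\chi_1w_1,\quad v_*=Gf_*+\chi_2w_2,\qquad w_1=G(g-g_*),\quad w_2=G(f-f_*).
\]

\emph{Step 1: $(u_*,v_*)$ has finite energy.} Let $S$ be the closure of a bounded open set outside $B_\Lambda$. Consider the operator
\[
T\psi=u_*^{-1}G(\psi g_*),\qquad T:L^2(S,v_*g_*)\to L^2(S,u_*f_*).
\]
Its adjoint is $T^*\phi=v_*^{-1}G(\phi f_*)$. The kernel is positive and weakly singular. So $T$ is compact, and there are bounded non-zero $\phi,\psi\ge0$ with $T\psi=\lambda\phi$ and $T^*\phi=\lambda\psi$, where $\lambda=\|T\|$. Extend them by zero.

If $\lambda^2pq>1$, choose $k$ with $1/(p\lambda)<k<q\lambda$. For small $\varepsilon>0$, the pair
\[
\big((1-\varepsilon k\phi)^{1/q}u_*,\ (1-\varepsilon\psi)^{1/p}v_*\big)
\]
is then a supersolution. Indeed, on $S$ the corresponding potentials equal $(1-\varepsilon\lambda\phi)u_*$ and $(1-\varepsilon k\lambda\psi)v_*$, and off $S$ they have only decreased. This contradicts minimality. Hence $\|T\|\le(pq)^{-1/2}<1$.

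Let $\zeta$ be Lipschitz with compact support outside $B_\Lambda$. The bound on $T$ gives
\begin{align*}
\Big(1-\frac1{\sqrt{pq}}\Big)\int\zeta^2(u_*f_*+v_*g_*)&\le\int\zeta^2(u_*f_*+v_*g_*)-2\langle\zeta f_*,G(\zeta g_*)\rangle\\
&=\iint G(x,y)\big(\zeta(x)-\zeta(y)\big)^2f_*(x)g_*(y).
\end{align*}
Take $\zeta=\eta-\eta_\Lambda$, where $\eta$ is the linear cut-off between $B_r$ and $B_{r'}$, with $r'>r\ge2\Lambda$. By Lemma \ref{apriori}(b) and Young's inequality, $W(r)=\int_{B_r}\ell_*^{-n}$ satisfies
\[
W(r)\le L'+\frac C{(r'-r)^\gamma}\int_{B_{r'}}\ell_*^{\gamma-n}\le L'+\frac12W(r')+\frac{C|B_{r'}|}{(r'-r)^n},
\]
with $L'$ independent of $r,r'$. By \eqref{iter} and $\theta\le\omega_n$, $W$ is bounded.

Apply Proposition \ref{local} to $(u_*,v_*)$ with the cut-off functions $\eta_j$, $j\to\infty$. By H\"older's inequality outside a large fixed ball, $\cE\to0$. Therefore
\begin{equation}\label{I12}
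\cD(\tilde f_*,\tilde g_*)+I_1+I_2\le o(1),\qquad I_1=\langle\delta\tilde f_*,\chi_1w_1\rangle,\quad I_2=\langle\delta\tilde g_*,\chi_2w_2\rangle .
\end{equation}

\emph{Step 2: the estimate of $I_2$.} Let $s>s_0:=\mu/(\Lambda|B_\Lambda|)$. By \eqref{neck}, $\{g>s\}\cap B_1$ is a union of components of $\{\tilde g_*>s\}$, and the other components lie outside $B_\Lambda$. Hence
\[
\sigma_{\tilde g_*}(\overline B_1)\ge\int_{B_1}(g-s_0)_+\ge(1-\Lambda^{-1})\mu .
\]
Since $f=f_*$ on $B_R$, \eqref{green} gives $w_2=(1+O(R^{-1}))w_2(o)$ on $\overline B_1$, and $\int_{B_\Lambda\setminus B_1}gw_2\le C\Lambda^{-1}\mu w_2(o)$. Thus, for large $\Lambda$,
\[
I_2\ge n\,\sigma_{\tilde g_*}(\overline B_1)\inf_{B_1}w_2-(n-\beta)\int_{B_\Lambda}gw_2\ge\frac\beta2\,\mu\,w_2(o).
\]
By \eqref{neck} and \eqref{green}, $u$ is comparable to $\mu G(o,\cdot)$ on $B_\Lambda\setminus B_2$. Since $g=g_*$ on $B_{\Lambda/2}$, we also have $w_1\ge cw_1(o)$ on $B_{\Lambda/4}$. Outside $B_{2R}$ we have $u_*=u-w_1$, and so $f-f_*\ge\min\{1,q\}fw_1/u$. Consequently
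\begin{equation}\label{I2}
I_2\ge c\int_{B_{\Lambda/4}\setminus B_{2R}}u\,(f-f_*)\ge c\,w_1(o)\int_{B_{\Lambda/4}\setminus B_{2R}}f .
\end{equation}

\emph{Step 3: the estimate of $I_1$.} Let $s_1$ be the supremum of $f$ on $B_{2R}\setminus B_{R/2}$. The values of $f$ on this annulus are comparable, by \eqref{green}, and the annulus contains a ball of radius $R/2$. So \eqref{pigeon} gives $s_1|B_{2R}|\le C\mu'/\log\Lambda$. As in Step 2,
\[
\sigma_{\tilde f_*}(\overline B_{R/2})\ge\int_{B_{2R}}(f-s_1)_+\ge\int_{B_{2R}}f-\frac{C\mu'}{\log\Lambda}.
\]
Moreover $w_1=(1+O(R/\Lambda))w_1(o)$ on $B_{2R}$. Hence
\[
I_1\ge w_1(o)\Big(\frac\alpha2\int_{B_{2R}}f-\frac{C\mu'}{\log\Lambda}\Big).
\]
Adding \eqref{I2}, we find $I_1+I_2\ge c\mu'w_1(o)$ if $\Lambda$ is large enough, uniformly in $j$.

Now \eqref{I12} forces $w_1(o)=0$. So $g_*=g$ and $u_*=u$, and the energy is finite. It also forces $\cD(\tilde f,\tilde g)\to0$. Lemma \ref{rigid} and \eqref{tors} complete the proof.
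\end{proof}

\section{Integral Estimates and Proofs of the Main Theorems}

\subsection{Proof of Theorem \ref{T1}: The Subcritical Case}

Let $N>n$ and $W(r)=\int_{B_r}\ell^{-N}$. Proposition \ref{local} and Young's inequality give
\[
W(r)\le\tfrac12W(r')+C(r'-r)^{-N}|B_{r'}|\qquad(r<r').
\]
By \eqref{iter}, $W(R)\le CR^{n-N}\to0$ as $R\to\infty$. This is impossible for a positive solution.

\subsection{Proof of Theorem \ref{T1}: The Critical Case}

Let $N=n$ and let $(u,v)$ solve \eqref{sys}. We show that it has a neck.

\emph{Step 1: peaks.} Put $w_\lambda=\lambda^{n-\alpha}\int_1^2P_{t\lambda^2}f\,dt$. By Lemma \ref{apriori}(a), $w_\lambda\le C$. By parts (a) and (c) of that lemma, there is $c_0>0$ such that $w_\lambda(y)\ge c_0$ whenever $\ell(y)=\lambda$ and $\ell\ge\lambda/2$ on $B(y,\lambda)$. For $\Lambda\ge1$, call $(y,\lambda)$ a \emph{$\Lambda$-peak} if
\[
\ell\ge\frac\lambda2\ \text{ on }B(y,\Lambda\lambda),\qquad w_\lambda(y)\ge c_0,\qquad w_\lambda\le w_\lambda(y)+\frac1\Lambda\ \text{ on }B(y,\lambda).
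\]
For every $x$ there is a $\Lambda$-peak with
\begin{equation}\label{pick}
\lambda\le\ell(x),\qquad d(x,y)\le C\Lambda\ell(x).
\end{equation}
To find it, first move repeatedly to a point within distance $C\Lambda\ell$ at which $\ell$ is less than half its current value. By completeness this process stops, at a point $x'$. Put $\lambda=\ell(x')$. Then make steps of length less than $\lambda$, each increasing $w_\lambda$ by more than $1/\Lambda$, for as long as possible. At most $\Lambda\sup w_\lambda$ such steps can be made.

Given a cut-off function $\eta$, take $A=\{\tilde f>s\}$ and $A'=\{\tilde g>s'\}$ in Proposition \ref{defect}, and define
\[
e_\eta=\frac1{2\Gamma(m)}\iiint t^{m-2}\,1_{A'}\,e^{-n\tau_{A'}/2t}\big(E+\sfc|X+n\nabla\tau_{A'}|^2\big)\,ds\,ds'\,dt ,
\]
where empty level sets contribute zero. By \eqref{lower}, $\int_Me_\eta\le\cD(\tilde f,\tilde g)$. The measure $e_\eta\,d\mathrm{vol}$ is invariant under rescaling.

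\emph{Step 2: peaks with small defect exist.} We claim that for every $\Lambda$ there are a $\Lambda$-peak and a cut-off function $\eta$, equal to $1$ on $B(y,\Lambda\lambda)$, such that
\begin{equation}\label{good}
\int_{B(y,\lambda)}e_\eta\le\frac{\theta(y,\lambda)}\Lambda .
\end{equation}
Suppose that this fails for some $\Lambda$, and let constants depend on it. Put
\[
W(r)=\sup_{\lambda>0}\lambda^{-n}\,|\{\ell<\lambda\}\cap B_r|<\infty .
\]
For $r<r'$, let $\varrho=(r'-r)/2$, and let $\eta$ be the linear cut-off between $B_{r+\varrho}$ and $B_{r'}$.

If $\lambda\le\varrho/C$, choose a maximal $C\lambda$-separated subset of $\{\ell<\lambda\}\cap B_r$, with $C$ large. The peaks $(y_i,\lambda_i)$ attached to its points by \eqref{pick} have disjoint balls $B(y_i,\lambda_i)$, and $\eta=1$ on each $B(y_i,\Lambda\lambda_i)$. By volume comparison and the failure of \eqref{good},
\[
\lambda^{-n}|\{\ell<\lambda\}\cap B_r|\le C\sum_i\theta(y_i,\lambda)\le C\sum_i\theta(y_i,\lambda_i)\le C\cD(\tilde f,\tilde g).
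\]
For larger $\lambda$, the left-hand side is at most $C\varrho^{-n}|B_r|$. On the other hand, for $0<a<n$, a dyadic decomposition of $\{\ell<\varepsilon\varrho\}$ gives
\begin{equation}\label{dyadic}
\varrho^{-a}\int_{B_{r'}}\ell^{a-n}\le C\varepsilon^aW(r')+\varepsilon^{a-n}\varrho^{-n}|B_{r'}| .
\end{equation}
With Proposition \ref{local} we obtain $W(r)\le\frac12W(r')+C\varrho^{-n}|B_{r'}|$. So \eqref{iter} yields
\[
W(R)\le C\theta(o,R)\le C .
\]

Since $W$ is positive and non-decreasing, $\theta(o,R)\ge c$ for all $R$, and hence $\theta\ge c$ everywhere. By \eqref{dyadic}, $\cD(\tilde f,\tilde g)\le C$ for all the cut-off functions $\eta_R$. As \eqref{good} fails, the number of $\Lambda$-peaks with disjoint balls $B(y,\lambda)$ is bounded. In view of \eqref{pick}, this forces $\ell\ge cd$.

Lemma \ref{slow} now provides $R_i\to\infty$ with $Q(2R_i)\to0$. Splitting the integral at $\ell=\varepsilon R$ and $\ell=R/\varepsilon$ gives
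\[
R^{-a}\int_{B_{2R}}\ell^{a-n}\le C\varepsilon^a+C_\varepsilon Q(2R)+C\varepsilon^{n-a}.
\]
Thus $\cD(\tilde f,\tilde g)\to0$ for $\eta=\eta_{R_i}$. Any fixed $\Lambda$-peak then satisfies \eqref{good} for large $i$, a contradiction.

\emph{Step 3: the limit at these peaks.} Take the peaks of Step 2 with $\Lambda=j\to\infty$. Rescale by $\lambda$, take $o=y$, and normalize the measure by $|B_1|=\omega_n$. Then $u,v\le C$ on $B_j$, and $\int_{B_1}e_\eta\to0$. Since $w:=w_1$ satisfies $w(o)\ge c_0$, Lemma \ref{apriori}(a) bounds $u,v$ from below on each $B_R$.

We can choose levels $s'=s'_j$, in a fixed compact subinterval of $\R_+$, such that $A'\supset B_1$ and, with $Y=-n\nabla\tau_{A'}$,
\begin{equation}\label{small}
\int_{B_1}\big(E+\sfc|X-Y|^2\big)\to0\qquad\text{in }L^1_{\rm loc}(\R_+^2,ds\,dt).
\end{equation}
Here we used \eqref{tors} to bound the weight $e^{-n\tau_{A'}/2t}$ from below.

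We show that $Y$ is small near $o$. Recall that $\nabla P_t1_{A_s}=-\sfc X/2t$, where $A_s=\{\tilde f>s\}$, and integrate over $t\in[1,2]$ and over $s$. The difference $f-\tilde f$ and the levels $s>C$ are supported outside $B_j$, so they contribute $o(1)$ to $\nabla w$ on $B_1$. The levels $s<\varepsilon$ contribute $O(\varepsilon)$. By \eqref{small},
\[
\nabla w=-\bar{\sfc}\,Y+O(\varepsilon)+o(1)\quad\text{in }L^2(B_1),\qquad\bar{\sfc}=\int_1^2\!\!\int_\varepsilon^C\frac{\sfc}{2t}\,ds\,dt .
\]
We have $\bar{\sfc}\ge c$ on $B_1$, uniformly for small $\varepsilon$, because low level sets contain $B_1$.

The function $w(o)+1/j-w$ is non-negative on $B_1$, equals $1/j$ at $o$, and has bounded Laplacian. For small $r$, the Harnack inequality \cite{SC} bounds it by $Cr^2+o(1)$ on $B_{2r}$. The Caccioppoli inequality then gives
\[
\fint_{B_r}|Y|^2\le C\fint_{B_r}|\nabla w|^2+o(1)\le Cr^2+o(1).
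\]
Finally, $t\cR_{A_s}\le E+\sfc|X-Y|^2+|Y|^2$, and $\nabla\cR_{A_s}$ is bounded for $(s,t)$ in a compact set. Average over $B_r$, let $j\to\infty$, and then let $r\to0$. We conclude that $\cR_{A_s}(o,t)\to0$ in $L^1_{\rm loc}(\R_+^2)$.

By Lemma \ref{limit}, the rescaled solutions converge to a radially decreasing solution $(U,V)$ on $\R^n$. It is continuous at the origin by Lemma \ref{apriori}(c). By Lemma \ref{radneck} it has a $\Lambda$-neck, with $\Lambda$ as in Proposition \ref{neckrigid}. The inequalities \eqref{neck} are strict, so by Lemma \ref{limit} they hold for the rescaled solutions when $j$ is large. Proposition \ref{neckrigid} shows that $M=\R^n$, $u\in L^{q+1}$ and $v\in L^{p+1}$.

\emph{Step 4: Euclidean space.} Hang \cite{Hang} proved that, for $0<2m<n$ and all critical $(p,q)$, positive solutions of the integral system on $\R^n$ with $u\in L^{q+1}$ and $v\in L^{p+1}$ are smooth and radially decreasing about a common point. Such solutions exist: they are obtained by normalizing Lieb's maximizers \cite{Lieb} of the Hardy--Littlewood--Sobolev inequality. By \cite{CLO,YYL}, every positive continuous solution of $u=Gu^{\frac{n+2m}{n-2m}}$ on $\R^n$ has the form \eqref{bubble}. This proves Theorem \ref{T1}.\qed

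\subsection{Proof of Theorem \ref{T2}}

By Proposition \ref{repr}, every solution of \eqref{pde} solves \eqref{sys}, so Theorem \ref{T1} applies. Conversely, the smooth Euclidean solutions of \eqref{sys} solve \eqref{pde}.\qed

\subsection{Proof of Theorem \ref{T3}}

The functions $f_j=(\phi(u)-1/j)_+$ and $g_j=(\psi(v)-1/j)_+$ have compact support, and $Gg_j\le u$, $Gf_j\le v$. Put
\[
\mathcal I=\int u\phi(u)=\langle\phi(u),G\psi(v)\rangle=\int v\psi(v).
\]
By \eqref{layer},
\[
\langle\sigma_{f_j},Gg_j\rangle\le\langle\sigma_{f_j},u\rangle\le\int_0^{\sup\phi(u)}\phi^{-1}(s)\,|\{\phi(u)>s\}|\,ds=\mathcal I-\int\Phi(u).
\]
Likewise $\langle\sigma_{g_j},Gf_j\rangle\le\mathcal I-\int\Psi(v)$. By monotone convergence, $\langle f_j,Gg_j\rangle\to\mathcal I$. So \eqref{poh} gives
\[
0\le\limsup_{j\to\infty}\cD(f_j,g_j)\le(n-2m)\,\mathcal I-n\int\Phi(u)-n\int\Psi(v).
\]
Suppose that the right-hand side vanishes. For each $s$, the sets $\{f_j>s\}$ and $\{g_j>s\}$ stay in a fixed bounded set, so their torsion functions are uniformly bounded. Lemma \ref{rigid} then gives $M=\R^n$.\qed

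\end{document}
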